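\documentclass[]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}

\title{The Genus Range of Unobstructed Curves on Rationally Connected Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hilb}{Hilb}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth Fano threefold and $\beta$ a large curve class in the interior of its movable cone. We determine asymptotically the genera for which the Hilbert scheme of smooth curves of class $\beta$ has a component of the expected dimension. Such a component exists in every genus up to $(\frac{2\sqrt2}{3}-\varepsilon)\vol(\beta)$ and in no genus above $(\frac{2\sqrt2}{3}+\varepsilon)\vol(\beta)$, where $\vol(\beta)$ is the volume of the curve class. The same threshold holds for $K_X$-negative complete intersection classes on any rationally connected threefold. The curves are obtained by partially normalizing reducible determinantal curves. We also locate the corresponding transition in $\PP^r$, at $g^2=\frac{8}{9(r-2)}d^3$.
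\end{abstract}

\tableofcontents

\section{Introduction}
We begin with the standard dimension estimate for the Hilbert scheme and what is known about its sharpness, and then state our results.

Let $X$ be a smooth projective threefold with canonical bundle $K$. A \emph{curve class} is the numerical class of a $1$-cycle with integer coefficients. Write $\mathcal H_{\beta,g}(X)$ for the union of the components of the Hilbert scheme whose general point is a smooth connected curve of class $\beta$ and genus $g$. Each component has dimension at least
$$\chi(\cN_{C/X})=-K\cdot\beta ,$$
the \emph{expected dimension}. We call $C$ \emph{unobstructed} if $H^1(\cN_{C/X})=0$. In that case $[C]$ is a smooth point of a component of the expected dimension.

The number $-K\cdot\beta$ does not depend on $g$, so one would like to know for which $g$ it is attained. For curves of degree $d$ in $\PP^3$, Pareschi \cite{P} found components of dimension $4d$ for all genera up to a constant times $d^{3/2}$. The constructions of Fl\o ystad \cite{F} and Walter \cite{W} reach $g\sim\kappa d^{3/2}$, where
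$$\kappa=\frac{2\sqrt2}{3}.$$
This is the constant given by determinantal curves, and it also occurs in the work of Ellingsrud and Hirschowitz \cite{EH} on normal bundles. Chen \cite{Ch} studied the smooth quadric threefold. He showed that the expected dimension is attained for $g<\frac{2}{15\sqrt5}d^{3/2}+O(d)$ and is not attained for $g>\frac1{\sqrt2}d^{3/2}+O(d)$. He also observed that his construction breaks down on a quartic threefold, where determinantal curves are obstructed.

We answer the question asymptotically for rationally connected threefolds. The answer involves the volume of a curve class, introduced by Xiao \cite{X} and studied by Lehmann and Xiao \cite{LX}:
$$\vol(\beta)=\inf_{A\ \mathrm{ample}}\sqrt{(A\cdot\beta)^3/A^3}.$$
If $B$ is an ample real divisor class, then $\vol(B^2)=B^3$ by the Khovanskii--Teissier inequality. By the Hodge index theorem, $B\mapsto B^2$ is a local diffeomorphism from the ample cone to $N_1(X)_{\mathbb R}$. So the classes $B^2$ form an open cone, on which $\vol$ is continuous.

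\begin{theorem}\label{main}
Let $X$ be a smooth projective rationally connected threefold with an ample divisor $H$. Let $\Sigma\subset N_1(X)_{\mathbb R}$ be a closed cone whose nonzero elements have the form $B^2$, with $B$ an ample real class and $K\cdot B^2<0$. For every $\varepsilon>0$ there are constants $c$ and $d_0$ such that the following holds for each curve class $\beta\in\Sigma$ of degree $d=H\cdot\beta\geq d_0$.
\begin{itemize}
\item[(a)] For every integer $g$ with $cd\leq g\leq(\kappa-\varepsilon)\vol(\beta)$, there is an unobstructed smooth connected curve on $X$ of class $\beta$ and genus $g$.
\item[(b)] If $\Sigma\setminus\{0\}$ lies in the interior of the cone spanned by free rational curves, the same is true for $0\leq g\leq cd$.
\item[(c)] If $g\geq(\kappa+\varepsilon)\vol(\beta)$, every component of $\mathcal H_{\beta,g}(X)$ has dimension at least $\frac\varepsilon2\vol(\beta)$, which exceeds $-K\cdot\beta$.
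\end{itemize}
\end{theorem}

On a Fano threefold all the hypotheses hold throughout the interior of the movable cone of curves.

\begin{corollary}\label{fano}
Let $X$ be any smooth Fano threefold, let $\Sigma$ be a closed cone with $\Sigma\setminus\{0\}$ in the interior of the movable cone of curves, and let $\varepsilon>0$. For all curve classes $\beta\in\Sigma$ of large degree, $\mathcal H_{\beta,g}(X)$ has a generically smooth component of the expected dimension if $0\leq g\leq(\kappa-\varepsilon)\vol(\beta)$, and has no component of the expected dimension if $g\geq(\kappa+\varepsilon)\vol(\beta)$.
\end{corollary}

Here are some examples. On a smooth quadric, cubic or quartic in $\PP^4$, the threshold is
$$\frac23\,d^{3/2},\qquad \sqrt{\frac8{27}}\,d^{3/2},\qquad \frac{\sqrt2}{3}\,d^{3/2}$$
respectively. The first value closes the gap between the constants $0.059\ldots$ and $0.707\ldots$ of \cite{Ch}. For curves of tridegree $(d_1,d_2,d_3)$ in $\PP^1\times\PP^1\times\PP^1$, with the ratios $d_i/d_j$ bounded, the threshold is $2\sqrt{d_1d_2d_3}$.

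Part (c) comes from a bound that holds on every threefold.

\begin{theorem}\label{lower}
Let $X\subset\PP^n$ be a smooth threefold of degree $\delta$. There is a constant $c$, depending only on $n$ and $\delta$, such that for $\beta$ of degree $d$ every component of $\mathcal H_{\beta,g}(X)$ has dimension at least
$$g-\kappa\sqrt{d^3/\delta}-cd.$$
\end{theorem}

For instance, an isolated smooth curve on a smooth quintic threefold has genus at most $\sqrt{8/45}\,d^{3/2}+O(d)$.

We next turn to projective space. Following \cite{Ch}, let $l_{d,g,r}$ be the least dimension of a component of the Hilbert scheme whose general point is a smooth connected nondegenerate curve of degree $d$ and genus $g$ in $\PP^r$. For $r\geq4$ the expected dimension is negative once $g$ is a large multiple of $d$. The natural question is then where $l_{d,g,r}$ ceases to be $O(d)$.

\begin{theorem}\label{Pr}
Let $r\geq3$ and $\kappa_r=\kappa/\sqrt{r-2}$. There is a constant $c_r$ such that
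$$l_{d,g,r}\geq g-\kappa_r d^{3/2}-c_rd$$
whenever such curves exist. Conversely, for every $\varepsilon>0$, all large $d$ and all $0\leq g\leq(\kappa_r-\varepsilon)d^{3/2}$, such curves exist and $l_{d,g,r}\leq c_rd$.
\end{theorem}

A curve in $\PP^r$ is called rigid if its only deformations are projective motions; see \cite{HM}. A rigid curve lies on a component of dimension at most $r^2+2r$, so its genus is at most $\kappa_rd^{3/2}+O(d)$. Thus \cite[Conjecture 1.6]{Ch} holds with $\lambda_r=\kappa_r$, and for $r=4$ the constant $3$ of \cite[Theorem 1.5]{Ch} becomes $2/3$.

The lower bounds refine the idea of \cite{Ch} of deforming a curve inside a surface of low degree; we let the surface move as well. For existence we attach rational curves and smooth, as in \cite{HH, S, P} and \cite{KMM, GHS}. This alone is too costly. A determinantal curve can have an obstruction space of dimension proportional to $d$, and removing it by attaching rational curves would use a fixed proportion of the degree. The main new step is to remove almost all obstructions by \emph{separating} nodes of a reducible determinantal curve. This costs no degree and only $O(d)$ in genus.

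We work over $\mathbb C$, and $h_Y$ denotes the Hilbert function of a projective variety $Y$.

\section{The Hilbert scheme of curves on a threefold}
This section contains the proofs of Theorem \ref{lower} and Theorem \ref{main}(c). We first count the deformations of a curve together with a surface containing it. Then we find a surface of nearly minimal degree that is generically smooth along the curve.

The following is a relative version of the estimate in \cite[Section 2.2]{Ch}.

\begin{proposition}\label{flag}
Let $C\subset\PP^n$, $n\geq4$, be a smooth connected curve of degree $d$ and genus $g$. Let $G_1,\ldots,G_{n-3}$ be forms of degree $a$ and $F$ a form of degree $m$. Suppose they vanish on $C$ and have independent differentials at a general point of $C$. If $Y$ is the scheme defined by the $G_i$, then
$$\dim_{[C]}\Hilb(Y)\geq g-\big((n-3)a+m\big)d+h_C(m).$$
\end{proposition}

\begin{proof}
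Put $V=H^0(\cO_{\PP^n}(m))$, and let $\mathcal F\subset\Hilb(Y)\times V$ be the scheme of pairs $(C',F')$ with $F'|_{C'}=0$. The differentials of the given forms define a complex
$$\cN_{C/\PP^n}\longrightarrow E=\cO_C(a)^{\oplus(n-3)}\oplus\cO_C(m)$$
in degrees $0$ and $1$. Denote its hypercohomology by $\mathbb H^i$.

The map $\mathcal F\to V$ has relative tangent space $\mathbb H^0$ and obstruction space $\mathbb H^1$ at $(C,F)$. Indeed, given a small extension of Artin rings and a lifting of $F'$, lift the curve locally in $\PP^n$. The differences of the local liftings form a $1$-cochain in $\cN_{C/\PP^n}$, and the values of the equations on them form a $0$-cochain in $E$. Together they give a class in $\mathbb H^1$ that vanishes exactly when the pair lifts. As in \cite[I.2]{Ko}, we obtain
$$\dim_{(C,F)}\mathcal F\geq\dim V+\dim\mathbb H^0-\dim\mathbb H^1 .$$
The cokernel of $\cN_{C/\PP^n}\to E$ has finite support, so this map is surjective on $H^1$ and $\mathbb H^2=0$. Therefore
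$$\dim\mathbb H^0-\dim\mathbb H^1=\chi(\cN_{C/\PP^n})-\chi(E)=g-1+\big(n+1-(n-3)a-m\big)d .$$
The fiber of $\mathcal F$ over $[C]\in\Hilb(Y)$ has dimension $\dim V-h_C(m)$, and the claim follows.
\end{proof}

We will find $F$ after projecting to $\PP^4$. It is important for Section 4 that the constants in the second part of the next lemma are absolute.

\begin{lemma}\label{second}
Let $Y=\{G=0\}\subset\PP^4$ be an integral hypersurface of degree $a$, and let $\Gamma\subset Y$ be an integral curve of degree $d$ not contained in $Y_{sing}$. Let $s$ be the least degree of a form vanishing on $\Gamma$ but not on $Y$. Then there is a form $F$ of degree $s+a^2s$ vanishing on $\Gamma$ such that $dF$ and $dG$ are independent at a general point of $\Gamma$.

If $s\geq a$, one can instead take $F$ of degree $m=s+168a$, and
$$h_\Gamma(m)\geq \frac{a(s-a)^3}{6},\qquad a^3\leq24d .$$
\end{lemma}

\begin{proof}
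Let $F_0$ be a form of degree $s$ as in the statement, and let $\mu$ be the order of vanishing of $F_0|_Y$ along $\Gamma$. Then $\mu=\sum n_S\mu_S$. Here $S$ runs over the components of $\mathrm{div}(F_0|_Y)$ containing $\Gamma$, the integer $n_S$ is the coefficient of $S$, and $\mu_S$ is the multiplicity of $S$ along $\Gamma$. In particular $\mu\leq\sum n_S\deg S\leq as$.

The derivations $(\partial_kG)\partial_l-(\partial_lG)\partial_k$ change degrees by $a-2$ and generate the tangent sheaf of the affine cone over $Y$ on its smooth locus. Applying $\mu-1$ suitable ones to $F_0$ gives a form of degree at most $s+\mu a$ whose restriction to $Y$ has order exactly one along $\Gamma$. Its degree can be raised by multiplying by general linear forms. This proves the first assertion.

Suppose $s\geq a$. By the minimality of $s$, the Hilbert functions of $\Gamma$, of each $S$ and of $Y$ agree in degree $s-1$. Their common value is
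$$\sum_{j=0}^{a-1}\binom{s-j+2}{3}\geq\frac16\sum_{j=0}^{a-1}(s-j)^3\geq\max\Big\{\frac{a(s-a)^3}{6},\ \frac{as^3}{24}\Big\},$$
where the last bound uses $s-j\geq s(1-j/a)$. Since $h_\Gamma(s-1)\leq sd$, we get $as^2\leq24d$. This gives both inequalities of the lemma, and it remains to show $\mu\leq168$.

Chardin's bound \cite{Cha} states that $h_S(k)\leq\deg S\cdot\binom{k+2}{2}$ for an integral surface $S$. Taking $k=s-1$ gives $\deg S\geq as/24$, so $\sum n_S\leq24$. A general hyperplane section of $S$ is an integral curve inside a complete intersection of type $(a,s)$ in $\PP^3$. Its arithmetic genus is therefore at most $1+as^2\leq25d$. It has $d$ planar points of multiplicity at least $\mu_S$, so $\binom{\mu_S}{2}\leq25$ and $\mu_S\leq7$. Hence $\mu\leq168$.
\end{proof}

The constant $\kappa$ now appears through the identity
$$\max_{x\geq0}\Big(xd-\frac{ax^3}{6}\Big)=\kappa\sqrt{d^3/a}.$$
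Suppose that in Proposition \ref{flag} we have $m=s+168a$ with $s\geq a$, and $h_C(m)\geq a(s-a)^3/6$. Taking $x=s-a$, we find
\begin{equation}\label{basic}
\dim_{[C]}\Hilb(Y)\geq g-\kappa\sqrt{d^3/a}-(n+166)ad .
\end{equation}

\begin{proof}[Proof of Theorem \ref{lower}]
We may assume $n\geq4$. Let $C$ be a general member of the given component, and fix $x\in C$. A general projection $\pi\colon X\to\PP^4$ is finite and is an embedding over a neighborhood of $\pi(x)$. So $\pi(X)$ is a hypersurface of degree $\delta$ that is smooth at $\pi(x)$, and $\Gamma=\pi(C)$ has degree $d$. The cones over $n-3$ general projections give forms $G_i$ of degree $\delta$ that cut out $X$ near $x$. A small deformation of $C$ inside $\{G_1=\cdots=G_{n-3}=0\}$ is irreducible and meets this neighborhood, so it lies on $X$.

Apply Lemma \ref{second} to $\Gamma\subset\pi(X)$ with $a=\delta$, and pull $F$ back to $\PP^n$. The hypotheses of Proposition \ref{flag} hold, and $h_C\geq h_\Gamma$. If $s\geq\delta$ we conclude by (\ref{basic}). If $s<\delta$, then $\deg F\leq\delta+\delta^3$ and Proposition \ref{flag} gives the stronger bound $g-cd$.
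\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
By compactness we may assume that the ray of $\beta$ is close to that of a fixed $B^2\in\Sigma$. Choose a very ample $A$ whose ray is close to that of $B$, so that $\sqrt{(A\cdot\beta)^3/A^3}\leq(1+\frac\varepsilon4)\vol(\beta)$. Theorem \ref{lower}, applied to the embedding by $A$, gives the lower bound $\frac{3\varepsilon}{4}\vol(\beta)-O(d)$. This suffices because $\vol(\beta)$ has order $d^{3/2}$.
\end{proof}

\section{The Hilbert scheme of curves on a rationally connected threefold}
Here we prove the existence statements of Theorem \ref{main}. Throughout the section $X$ is rationally connected, so $H^i(\cO_X)=0$ for $i>0$. We start with a criterion for a partially normalized nodal curve to deform to an embedded smooth curve. We use it to build a sequence of unobstructed curves of asymptotically maximal genus. Finally we join such curves to reach every class and genus.

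\subsection{Partial normalizations of nodal curves}
Let $Z\subset X$ be a curve whose singularities are nodes. At each node $\nu$ fix analytic coordinates in which $Z=\{xy=z=0\}$. By a \emph{normal field} we mean a meromorphic section $v$ of the normal bundle of the normalization of $Z$ that is regular away from the nodes and has the following form at each node:
\begin{align*}
v&=(t/x+O(1))\,\partial_y+(w_1+O(x))\,\partial_z &&\text{on the $x$-axis},\\
v&=(t/y+O(1))\,\partial_x+(w_2+O(y))\,\partial_z &&\text{on the $y$-axis}.
\end{align*}
Put $t_\nu(v)=t$ and $\gamma_\nu(v)=w_1-w_2$. We use the same notation for normal fields twisted by a line bundle, and we trivialize $K$ by $dx\wedge dy\wedge dz$.

Let $U$ be a set of nodes, and let $f\colon D\to Z\subset X$ be the normalization at $U$. The map $f$ is unramified, and its normal sheaf $\cN_f$ is a vector bundle of rank two on $D$. Evaluating on the equations $xy$ and $z$ shows that $\cN_f$ is the sheaf of normal fields with
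$$\gamma_\nu=0\ \text{ for }\nu\notin U,\qquad t_\nu=0\ \text{ for }\nu\in U.$$
For a node $\nu$ of $Z$, let $\cN_f^\nu\supset\cN_f$ be the sheaf obtained by omitting the condition at $\nu$.

A $K$-twisted normal field $\eta$ and a normal field $v$ contract to a $1$-form on the normalization with at most simple poles. By the formulas above, the sum of its two residues over $\nu$ is
\begin{equation}\label{residue}
t_\nu(\eta)\gamma_\nu(v)-t_\nu(v)\gamma_\nu(\eta).
\end{equation}
This pairing gives the adjunction isomorphism $\cN_f\otimes K\cong\cN_f^\vee\otimes\omega_D$.

\begin{lemma}\label{smoothing}
Suppose that $D$ is connected, $Z$ is singular, and $H^0(\cN_f^\nu\otimes K)=0$ for every node $\nu$ of $Z$. Then $f$ deforms to an embedding of an unobstructed smooth connected curve of genus $p_a(D)$.
\end{lemma}

\begin{proof}
By duality $H^1(\cN_f)=0$. So the deformation space of $f$, with varying source, is smooth with tangent space $H^0(\cN_f)$.

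Fix $\nu$ and let $\cN^-\subset\cN_f$ be the subsheaf on which both $t_\nu$ and $\gamma_\nu$ vanish. Let $f'\colon D'\to X$ be the normalization of $Z$ at $U\setminus\{\nu\}$. Then $\cN^-$ is a submodule of $\cN_{f'}$ of colength one. By (\ref{residue}) we have $\cN_f^\nu\otimes K\subset\mathcal Hom(\cN^-,\omega_{D'})$. These two sheaves are equal, since each contains $\cN_{f'}\otimes K$ with colength one. Hence $H^1(\cN^-)=0$, and some global section of $\cN_f$ does not lie in $\cN^-$.

It follows that a general $v\in H^0(\cN_f)$ has $t_\nu(v)\neq0$ for all $\nu\notin U$ and $\gamma_\nu(v)\neq0$ for all $\nu\in U$. Take a deformation with parameter $\lambda$ tangent to $v$. It smooths every node of $D$, and the nearby maps are still unramified. They can fail to be injective only near a point $\nu\in U$. A common point of the two deformed branches there would have $x,y=O(\lambda)$. But at such points their $z$-coordinates differ by $\lambda\gamma_\nu(v)+O(\lambda^2)\neq0$. So the nearby maps are embeddings, and their images are unobstructed by semicontinuity.
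\end{proof}

The effect of attaching rational curves is well known; compare \cite{HH, GHS}. We need it in the following form.

\begin{lemma}\label{attach}
Let $Z'$ be the union of $Z$ with pairwise disjoint smooth rational curves $R$ having ample normal bundle. Suppose each $R$ meets $Z$ at one or two smooth points, without tangency. Let $f'$ be the normalization of $Z'$ at $U$, and let $\nu$ be a node of $Z'$. Then restriction to $Z$ embeds $H^0(\cN_{f'}^\nu\otimes K)$ into
$$\{\eta\in H^0(\cN_f^\nu\otimes K):\ \eta(p)\text{ is parallel to $R$ at each attaching point }p\neq\nu\}.$$
Here $\cN_f^\nu$ means $\cN_f$ if $\nu$ is an attaching point.
\end{lemma}

\begin{proof}
The bundle $\cN_{R/X}\otimes K\cong\cN_{R/X}^\vee\otimes\omega_R$ is a sum of line bundles of degree at most $-3$. A section with at most two simple poles is zero, so $\eta|_R=0$. Thus $t_p(\eta)=0$ at every attaching point $p$. For $p\neq\nu$, the condition $\gamma_p(\eta)=0$ says that $\eta|_Z$ has no $\partial_z$-component at $p$, which is the stated condition.
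\end{proof}

\subsection{Rational curves}
Let $\Phi\subset N_1(X)_{\mathbb R}$ be the interior of the convex cone spanned by the classes of free rational curves.

\begin{lemma}\label{rational}
There is a curve class $\rho$ with the following properties.
\begin{itemize}
\item[(i)] Let $\varphi$ be a sum, possibly empty, of classes of free rational curves. Let $Z\subset X$ be a curve and $p\neq p'$ points of $X$. Then there is a smooth rational curve of class $\rho+\varphi$ with ample normal bundle that passes through $p$ and $p'$ in general directions and meets $Z$ at no other point.
\item[(ii)] The cone $\Phi$ is nonempty. Each $\psi\in\Phi$ lies in an open cone in which every curve class of large degree has the form $\rho+\varphi$, with $\varphi$ as in (i).
\end{itemize}
\end{lemma}

\begin{proof}
Call $u\colon\PP^1\to X$ good if $H^1(u^*T_X(-4))=0$. Any two distinct points are the images of $0$ and $\infty$ under a very free map \cite[IV.3.9]{Ko}. Composing with $z\mapsto z^3$ makes this map good. The pairs joined by a good map of a given class form a Zariski open set, so finitely many classes $\rho_1,\ldots,\rho_k$ suffice for all pairs. Put $\rho=\sum\rho_i$.

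A good curve can be moved through a general third point while keeping $p$ and $p'$ fixed. It then meets a free curve of any prescribed free class, and the union smooths to a good curve through $p$ and $p'$ \cite[II.7.6]{Ko}. Repeating this gives a good curve of class $\rho+\varphi$ through $p$ and $p'$. A general deformation fixing the two points has general derivatives there, is an embedding \cite[II.3.14]{Ko}, and avoids $Z$ elsewhere \cite[II.3.7]{Ko}. This proves (i).

Tian and Zong \cite{TZ} proved that $CH_1(X)$ is generated by rational curves. Any rational curve can be smoothed to a free one after attaching enough very free curves \cite[II.7.9, II.7.10]{Ko}. So the free classes generate the lattice of curve classes, and $\Phi\neq\emptyset$. Choose finitely many free classes that generate this lattice and span a cone with $\psi$ in its interior. Their semigroup contains all lattice points in a translate of that cone, which proves (ii).
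\end{proof}

\subsection{Reducible determinantal curves}
Fix an ample divisor $A$ with $K\cdot A^2<0$. Riemann--Roch gives $\chi(kA)-\chi(K+kA)=-\frac{k^2}{2}K\cdot A^2+O(k)$. After replacing $A$ by a multiple, we may therefore assume that $A$ is very ample, has no higher cohomology, and satisfies
\begin{equation}\label{e}
\delta:=A^3\geq2,\qquad 1\leq e:=h^0(K+A)\leq h^0(A)-2 .
\end{equation}
In this subsection the implied constants depend only on $X$ and $A$. Put
$$n_s=\frac{s(s+1)}2,\qquad m_s=\lceil s^{5/3}\rceil .$$

\begin{proposition}\label{block}
For all large $s$ there is an integer $g_s=\frac{\delta}{3}s^3+O(s^2)$ such that $X$ contains an unobstructed smooth connected curve of class $n_sA^2+m_s\rho$ and genus $g_s$. The curve can be chosen disjoint from any given curve.
\end{proposition}

Note that $g_s=\kappa\vol(n_sA^2)+O(s^2)$.

Take general sections $a_1,\ldots,a_s,b_1,\ldots,b_s\in H^0(A)$, with divisors $A_i$ and $B_j$. Define
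$$C_{ij}=A_i\cap B_j,\qquad Z=\bigcup_{i+j\leq s+1}C_{ij}.$$
This is the analogue on $X$ of the classical arithmetically Cohen--Macaulay stick figure in $\PP^3$. The $n_s$ components are smooth and connected. Two components meet if and only if they share the index $i$ or the index $j$, and then they meet in $\delta$ nodes. So $Z$ has $2\delta\binom{s+1}{3}$ nodes. At each node we use the equations of the three surfaces through it as coordinates.

A local check shows that $\cI_Z$ is generated by the products $a_1\cdots a_kb_1\cdots b_{s-k}$ for $0\leq k\leq s$. These are the maximal minors of the bidiagonal $s\times(s+1)$ matrix whose $k$-th row has entries $a_k$ and $b_{s+1-k}$. Hence we have a resolution
\begin{equation}\label{HB}
0\to\cO_X(-(s+1)A)^{\oplus s}\to\cO_X(-sA)^{\oplus(s+1)}\to\cI_Z\to0 .
\end{equation}

We now choose the nodes to be separated. For each $p<q\leq s+1-e$ and each $j\leq e$, pick one point of $A_p\cap A_q\cap B_j$ and one point of $B_p\cap B_q\cap A_j$. Let $U$ be the set of these nodes, so that
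$$|U|=2e\binom{s+1-e}{2}=es^2+O(s).$$
Let $f\colon D\to X$ be the normalization of $Z$ at $U$. Since $\delta\geq2$, the curve $D$ is connected. We define
$$g_s=p_a(D)=n_s\big(g(C_{11})-1\big)+2\delta\binom{s+1}{3}-|U|+1=\frac\delta3s^3+O(s^2).$$

The obstruction space of $Z$ can have dimension of order $s^2$. The next lemma shows that almost none of it survives on $D$.

\begin{lemma}\label{small}
We have $h^0(\cN_f\otimes K)=O(s)$.
\end{lemma}

\begin{proof}
We first claim that for both $M=\cO_X$ and $M=K$ the map
$$t_U=(t_\nu)_{\nu\in U}\colon H^0(\cN_{Z/X}\otimes M)\longrightarrow\mathbb C^U$$
is surjective.

Consider the irreducible curve $A_p\cap A_q$. The groups $H^1(-A)$, $H^0(K)$ and $H^1(K-A)$ vanish. By the Koszul complex, the restrictions of $H^0(A)$ and $H^0(K+A)$ to this curve have dimensions $h^0(A)-2$ and $e$. Both are at least $e$ by (\ref{e}). Since the $B_j$ are general, the $e$ points of $U$ on $A_p\cap A_q$ impose independent conditions on $H^0(M+A)$.

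For $p<q$ and $u\in H^0(M+A)$, define an $M$-twisted normal field $v$ as follows. On $C_{ij}$ with $p\leq i\leq q$, put
$$v(b_j)=0,\qquad v(a_i)=u\cdot\prod_{s+1-q<l\leq s+1-p}b_l\ \Big/\prod_{p\leq k\leq q,\ k\neq i}a_k .$$
On the other components put $v=0$. Both products have $q-p$ factors, so $v(a_i)$ is a rational section of $M+A$, as required.

At a node of $C_{ij}\cap C_{ij'}$, the expression for $v(a_i)$ is regular and is the same on both branches, so $t=\gamma=0$. At a node of $C_{ij}\cap C_{i'j}$ with $i<i'$, we have $\gamma=0$ because $v(b_j)=0$. The values of $a_{i'}v(a_i)$ and $a_iv(a_{i'})$ on the two branches agree, and their common value is $t$. Thus $v\in H^0(\cN_{Z/X}\otimes M)$. Moreover, this value $t$ is zero unless $p\leq i<i'\leq q$. For $(i,i')=(p,q)$ it is a nonzero multiple of the value of $u$ at the node, since then $j\leq s+1-q$. By induction on $q-p$, the image of $t_U$ contains the coordinate vector of every point of $U$ on $A_p\cap A_q$. Exchanging the roles of the $a_i$ and the $b_j$ proves the claim.

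Now let $\eta\in H^0(\cN_f\otimes K)$. For every $v\in H^0(\cN_{Z/X})$, the residue theorem and (\ref{residue}) give $\sum_{\nu\in U}t_\nu(v)\gamma_\nu(\eta)=0$. By the claim for $M=\cO_X$, all $\gamma_\nu(\eta)$ vanish. So $H^0(\cN_f\otimes K)$ is the kernel of $t_U$ on $H^0(\cN_{Z/X}\otimes K)$. By the claim for $M=K$,
$$h^0(\cN_f\otimes K)=h^0(\cN_{Z/X}\otimes K)-|U| .$$

Since $Z$ is a local complete intersection of codimension two, $\mathcal Hom(\cI_Z,\cI_Z)=\cO_X$ and $\mathcal Ext^1(\cI_Z,\cI_Z)=\cN_{Z/X}$. As $H^1(K)=H^2(K)=0$, it follows that $H^0(\cN_{Z/X}\otimes K)=\mathrm{Ext}^1(\cI_Z,\cI_Z\otimes K)$. Using (\ref{HB}) in both arguments, the dimension of this group is at most
$$s(s+1)\,h^0(K+A)+\big(s^2+(s+1)^2\big)h^1(K)+s(s+1)\,h^2(K-A)=es(s+1).$$
Finally, $es(s+1)-|U|=O(s)$.
\end{proof}

Lemma \ref{smoothing} requires a vanishing statement for each of about $\delta s^3/3$ nodes, while we can afford only $o(s^2)$ rational curves. This will be enough because the sections involved have large support. Put $\ell=\lceil\sqrt s\,\rceil$, and assume $\ell\geq e+3$. Call $C_{ij}$ a \emph{border component} if $\min(i,j)\leq\ell$.

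\begin{lemma}\label{support}
Let $\nu$ be a node of $Z$, and let $\eta\in H^0(\cN_f^\nu\otimes K)$ be nonzero. If $\eta$ vanishes on all border components, then it is nonzero on at least $\ell-2$ components.
\end{lemma}

\begin{proof}
By symmetry we may assume that $\alpha=\eta(a_i)$ is nonzero on some $C_{ij}$ with $i,j>\ell$. This component contains no point of $U$. It meets $C_{i1},\ldots,C_{i\ell}$ in $\delta\ell$ nodes. At each of them, except possibly $\nu$, the condition $\gamma=0$ forces $\alpha$ to vanish.

Now $\alpha$ is a rational section of $(K+A)|_{C_{ij}}$, which has degree less than $\delta$. So $\alpha$ has at least $\delta\ell-1-\delta\geq\delta(\ell-2)$ poles. Each pole is simple and lies at a node with $t\neq0$. Hence $\eta$ is also nonzero on the other component through that node. Each such component accounts for at most $\delta$ poles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
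By a \emph{tooth} we mean a rational curve of class $\rho$ from Lemma \ref{rational}(i), attached at one general point of a component of $Z$ in a general direction. We choose the teeth pairwise disjoint. Say that a tooth \emph{excludes} $\eta$ if $\eta$ is not parallel to it at the attaching point. Given finitely many sections that are nonzero on a component, one tooth on that component excludes them all.

By Lemma \ref{small}, there is a set of $O(s)$ teeth such that every nonzero section of $\cN_f\otimes K$ is excluded by one of them. Attach two such sets. For each node $\nu$ of $Z$, the space $H^0(\cN_f\otimes K)$ has codimension at most one in $H^0(\cN_f^\nu\otimes K)$. So the sections of the latter space not yet excluded are the multiples of a single section $\eta_\nu$, possibly zero.

Attach a tooth to each of the $O(s^{3/2})$ border components. By Lemma \ref{support}, each surviving $\eta_\nu\neq0$ is nonzero on at least $\ell-2$ of the $n_s\leq s^2$ components. So one further tooth can be chosen to exclude a proportion at least $(\ell-2)/s^2$ of the survivors. There are $O(s^3)$ survivors at the start, and none is left after $O(s^{3/2}\log s)$ such steps. For large $s$ we have used fewer than $m_s$ teeth, and we add more to bring the number to exactly $m_s$.

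Let $Z'$ be the resulting curve and $f'$ its normalization at $U$. Lemma \ref{attach} gives $H^0(\cN_{f'}^\nu\otimes K)=0$ when $\nu$ is a node of $Z$. It gives the same when $\nu$ is an attaching point, because one of the first two sets of teeth does not involve $\nu$. Lemma \ref{smoothing} now produces the required curve. Since $Z$ and the teeth can be chosen disjoint from any given curve, so can a small deformation of $f'$.
\end{proof}

\subsection{Arbitrary class and genus}
Lemmas \ref{smoothing} and \ref{attach}, with $U=\emptyset$, have the following consequence.
\begin{itemize}
\item[($*$)] Take disjoint unobstructed smooth curves, and attach disjoint rational curves to their union as in Lemma \ref{attach}. If the result is connected, it deforms to an unobstructed smooth connected curve.
\end{itemize}
We will use one large curve from Proposition \ref{block} to supply most of the genus, and many small ones to fill out the class.

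\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
By compactness it suffices to fix $B^2\in\Sigma$ with $H\cdot B^2=1$ and to treat the classes $\beta=d(B^2+\theta)$, with $\theta$ small and $d$ large.

The classes $\tau A^2$, with $A$ an ample divisor and $\tau>0$ real, are dense near $B^2$. Since $\Phi$ is a nonempty open cone, we can choose such a class with
$$\psi:=B^2-\tau A^2\in\Phi,\qquad K\cdot A^2<0,\qquad \vol(\tau A^2)>\Big(1-\frac\varepsilon2\Big)B^3 .$$
Rescaling $A$ and $\tau$, we may assume that Proposition \ref{block} applies to $A$. For small $\theta$, the hypothesis $g\leq(\kappa-\varepsilon)\vol(\beta)$ gives $g\leq(1-\frac\varepsilon4)\kappa\vol(d\tau A^2)$. Hence, for large $d$,
\begin{equation}\label{fits}
g_s\leq g\quad\text{implies}\quad n_s\leq\tau d .
\end{equation}

Fix $s_0$ such that Proposition \ref{block} holds for all $s\geq s_0$, and put $\sigma=\tau(m_{s_0}+1)/n_{s_0}$. By taking $s_0$ large we make $\sigma$ so small that the segment from $\psi$ to $\psi-\sigma\rho$ lies in the open cone of Lemma \ref{rational}(ii). Set $c=\tau g_{s_0}/n_{s_0}+1$.

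Suppose $g\geq cd$. Let $s_1$ be the largest integer with $g_{s_1}\leq g-(c-1)d$, and put $k=\lfloor(\tau d-n_{s_1})/n_{s_0}\rfloor$. For large $d$ we have $s_1\geq s_0$, and (\ref{fits}) gives $s_1=O(\sqrt d)$ and $k\geq0$. Since $kg_{s_0}\leq(c-1)d$, the number
$$g'=g-g_{s_1}-kg_{s_0}$$
is nonnegative and $O(d)$. Let $s_2\geq s_0$ be the largest integer with $g_{s_2}\leq g'$. Then $s_2=O(d^{1/3})$ and $g'-g_{s_2}=O(d^{2/3})$.

Take disjoint curves from Proposition \ref{block}: one with $s=s_1$, $k$ with $s=s_0$, and one with $s=s_2$. If $s_2$ does not exist, then $g'$ is bounded, and we use a rational curve of class $\rho$ from Lemma \ref{rational}(i) as the last curve. Join these curves in a chain by $k+1$ rational curves of class $\rho$. Then attach $O(d^{2/3})$ further rational curves of class $\rho$, each at two points, to make the arithmetic genus exactly $g$. The class of the union is
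$$\beta'=\tau dA^2+k(m_{s_0}+1)\rho+o(d).$$
Thus $(\beta-\beta')/d=\psi-\sigma'\rho+\theta+o(1)$ for some $0\leq\sigma'\leq\sigma$. By Lemma \ref{rational}, for $\theta$ small and $d$ large we can attach one more rational curve, of class $\beta-\beta'$, at a single point. Now ($*$) proves (a).

For (b), let $c$ be the constant obtained in (a), and suppose $g\leq cd$ and $B^2\in\Phi$. Put $g'=g$ and omit the curves with $s=s_1$ and $s=s_0$. Then $\beta'=o(d)$, and the same argument applies with $B^2$ in place of $\psi$.
\end{proof}

\begin{remark}\label{nondeg}
Before the last step we may attach any fixed number of extra teeth, each through a general point of $X$. So if $X$ is a nondegenerate subvariety of a projective space, the curves can be taken nondegenerate.
\end{remark}

\begin{proof}[Proof of Corollary \ref{fano}]
By \cite{LX}, every class in the interior of the movable cone of curves is the positive product $\langle B^2\rangle$ of a class $B$ in the interior of the movable cone of divisors. A smooth Fano threefold has no small extremal contraction \cite{M}, so its movable divisors are nef. Thus $B$ is ample, $\langle B^2\rangle=B^2$, and $K\cdot B^2<0$.

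By \cite[Theorem 5.7]{JLR}, every rational ray in the interior of the movable cone of curves of a smooth Fano threefold contains the class of a very free rational curve. So this interior equals $\Phi$, and all three parts of Theorem \ref{main} apply. This last citation is needed only for $g\leq cd$, and only when the Picard number exceeds one.
\end{proof}

\section{The Hilbert scheme of curves in $\PP^r$}
It remains to prove Theorem \ref{Pr}. For the lower bound we apply (\ref{basic}) to equations found by projecting to $\PP^4$. For the upper bound we place unobstructed curves on a threefold of minimal degree $r-2$.

\begin{lemma}\label{rank}
Let $C\subset\PP^r$, $r\geq4$, be a smooth connected curve, and let $\Gamma\subset\PP^4$ be a general projection of $C$. Suppose that $k\geq1$ forms of degree at most $m$ vanish on $\Gamma$ and have independent differentials at a general point. Then there are $r-4+k$ forms of degree $m$ that vanish on $C$ and have independent differentials at a general point.
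\end{lemma}

\begin{proof}
For $x\in C$, let $V_m(x)\subset H^0(\cO_{\PP^r}(1))$ be the space of differentials at $x$ of the forms of degree $m$ vanishing on $C$. These spaces increase with $m$, so only finitely many occur. The projection is given by a general five-dimensional space $W$ of linear forms. For general $x$ and all $m$,
$$\dim\big(W\cap V_m(x)\big)=\max\{0,\ \dim V_m(x)-r+4\}.$$
By hypothesis the left side is at least $k$.
\end{proof}

\begin{lemma}\label{scroll}
For each $r\geq3$ there is a smooth nondegenerate rational threefold $Y\subset\PP^r$ of degree $r-2$, cut out by quadrics, whose hyperplane class $H$ satisfies $H^2\in\Phi$.
\end{lemma}

\begin{proof}
For $r=3$ and $r=4$ take $\PP^3$ and a smooth quadric. For $r\geq5$ take the rational normal scroll $Y=\PP(E)$, where $E=\bigoplus_{i=1}^3\cO_{\PP^1}(e_i)$ with $e_i\geq1$ and $\sum e_i=r-2$. A line $L$ in a fiber is free. Since $r-3\geq\max e_i$, there is a surjection $E\to\cO_{\PP^1}(r-3)$. The summands of its kernel have degree at most $\max e_i$, so the corresponding section is free. Its class is $H^2-L$. The classes $L$ and $H^2-L$ form a basis of $N_1(Y)_{\mathbb R}$, so their sum lies in $\Phi$.
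\end{proof}

\begin{proof}[Proof of Theorem \ref{Pr}]
For $r=3$ the lower bound is Theorem \ref{lower}. Let $r\geq4$, let $C$ be a general member of a component, and let $\Gamma$ be a general projection of $C$ to $\PP^4$. Let $G$ be a nonzero form of least degree $a$ vanishing on $\Gamma$. By minimality, $G$ is irreducible and some partial derivative of $G$ does not vanish on $\Gamma$. So Lemma \ref{second} applies, with $s\geq a$. Lemma \ref{rank}, used with $k=1$ and $k=2$, gives forms $G_1,\ldots,G_{r-3}$ of degree $a$ and $F$ of degree $m=s+168a$ as in Proposition \ref{flag}. By (\ref{basic}) the component has dimension at least
$$g-\kappa\sqrt{d^3/a}-(r+166)ad,\qquad\text{where } a^3\leq24d .$$

If $r-2\leq a\leq4(r-2)$, this is the desired bound. If $a>4(r-2)$, it is at least $g-\frac12\kappa_rd^{3/2}-O(d^{4/3})$, which also suffices.

Suppose $a<r-2$. The forms $G_i$ can be fixed independently of the general projection. Their zero locus has a three-dimensional component containing $C$. This component is nondegenerate, so its degree $\delta$ satisfies $r-2\leq\delta\leq a^{r-3}$. Its general projection is an integral hypersurface of degree $\delta>a$ containing $\Gamma$, whence $s\leq\delta$. So $m$ is bounded in terms of $r$, and Proposition \ref{flag} gives the lower bound $g-O(d)$.

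For the upper bound take $Y$ as in Lemma \ref{scroll}, with a line $L\subset Y$. Write $d=k(r-2)+j$ with $0\leq j<r-2$, and put $\beta=kH^2+jL$. The ray of $\beta$ tends to that of $H^2$, and $\kappa\vol(\beta)\sim\kappa_rd^{3/2}$. Also $K_Y\cdot H^2<0$, since $H^2\in\Phi$. By Theorem \ref{main} and Remark \ref{nondeg}, for large $d$ and $0\leq g\leq(\kappa_r-\varepsilon)d^{3/2}$ there is a smooth connected nondegenerate curve $C\subset Y$ of class $\beta$ and genus $g$ with $H^1(\cN_{C/Y})=0$. If $Y$ is cut out by $N$ quadrics, then $\cN_{Y/\PP^r}$ is a subbundle of $\cO_Y(2)^{\oplus N}$. Therefore
$$l_{d,g,r}\leq h^0(\cN_{C/Y})+h^0(\cN_{Y/\PP^r}|_C)\leq-K_Y\cdot\beta+N(2d+1)\leq c_rd .\qedhere$$
\end{proof}

\begin{remark}
Several questions are not settled here. Our results are asymptotic, and they do not describe what happens within $o(d^{3/2})$ of the threshold. Below the threshold, Theorem \ref{Pr} bounds $l_{d,g,r}$ but does not compute it. Finally, the construction does not apply to Calabi--Yau threefolds, where (\ref{e}) fails and there are no free rational curves. We do not know whether isolated smooth curves on a quintic threefold reach the constant $\sqrt{8/45}$ allowed by Theorem \ref{lower}.
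\end{remark}

\end{document}
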